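\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[a4paper,margin=3cm]{geometry}

\def\Ind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0\hbox to 0pt{\hss$#1\mid$\hss}
\lower.9\ht0\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\def\ind{\mathop{\mathpalette\Ind{}}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\tp}{\operatorname{tp}}
\newcommand{\Lstp}{\operatorname{Lstp}}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\bdd}{\operatorname{bdd}}
\newcommand{\Cb}{\operatorname{Cb}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\eq}{\mathrm{eq}}
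\newcommand{\eqL}{\equiv^{\mathrm{L}}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\M}{\mathbb{M}}

\title{Linearity over the stable part in $n$-dependent simple theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Chernikov and Hempel suggested that an $n$-dependent theory should be, in some sense, linear relative to its dependent part. We prove a precise form of this principle: in a simple theory which is $n$-dependent for some $n$, every type of SU-rank $1$ is one-based or stable. If the theory is supersimple of finite rank, it follows that the canonical base of $\tp(a/B)$ has a stable type over $\acl(a)\cap\acl(B)$. We deduce that such a theory has stable forking, that it is one-based if it is pseudofinite or $\omega$-categorical, and that its definable groups are stable modulo a finite-by-abelian normal subgroup. With no assumption on the rank, we show that an infinite field type-definable in a simple $n$-dependent theory has a unique generic type, and is algebraically closed if the theory is supersimple.
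\end{abstract}

\maketitle

\section{Introduction}

Much of geometric model theory rests on dichotomy theorems. An irreducible piece of a tame structure is either linear, meaning that it carries no rich family of plane curves, or else it is severely constrained. Zilber \cite{Zil} and Cherlin, Harrington and Lachlan \cite{CHL} proved that $\omega$-categorical strongly minimal sets are linear, Hrushovski \cite{Hru} proved the same for unimodular ones, and Buechler \cite{Bue} showed that a non-linear weakly minimal type has Morley rank $1$. These are theorems about stable theories. Linearity, in the form of one-basedness, makes equally good sense in simple theories \cite{HKP}. There, however, a non-linear type of rank $1$ can be unstable, as in pseudofinite fields, and can even live in an $\omega$-categorical structure \cite[Chapter 6]{Wag}.

In this article we show that the stable picture is restored by a purely combinatorial assumption, \emph{$n$-dependence}. This hierarchy of conditions was introduced by Shelah \cite{She} and developed in \cite{CPT}. It begins with NIP for $n=1$, and at level $n$ it forbids a formula from coding all subsets of an $n$-dimensional box. Random hypergraphs and multilinear forms show that the hierarchy is strict \cite{CPT,Hem,CH2,CH3}, and further examples come from composing relations with functions of bounded arity \cite{CH2,CH3,CHe}.

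Chernikov and Hempel observed that the known algebraic examples are all governed by multilinear maps. They proposed that $n$-dependence should imply ``linearity relative to the dependent part'' \cite[Section 1]{CH2}, see also \cite[Section 1]{CH3}. They did not give a general formulation, and stated as a test case the conjecture that $n$-dependent pure fields are dependent. In a simple theory both terms have a canonical meaning: linear means one-based, and dependent means stable. Our main result establishes the principle in this setting.

\begin{theorem}\label{thm: main}
Let $T$ be a simple theory which is $n$-dependent for some $n$. Then every type of SU-rank $1$ is one-based or stable. If $T$ is supersimple and the type is not one-based, then one of its non-forking extensions contains a strongly minimal formula.
\end{theorem}

Here stability of a type refers to all formulas, with arbitrary parameters. So a non-linear type of rank $1$ cannot carry any unstable structure without producing the $n$-independence property for every $n$. In finite rank this has a global form. Recall that a supersimple theory is one-based when $\Cb(a/B)\subseteq\acl(a)\cap\acl(B)$ for all $a$ and $B$.

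\begin{theorem}\label{thm: cb}
Let $T$ be supersimple of finite rank and $n$-dependent for some $n$. Then for every finite tuple $a$ and every set $B$, the type of $\Cb(a/B)$ over $\acl(a)\cap\acl(B)$ is stable.
\end{theorem}

\begin{cor}\label{cor: main}
Let $T$ be supersimple of finite rank and $n$-dependent for some $n$.
\begin{enumerate}
\item If $T$ is pseudofinite or $\omega$-categorical, then $T$ is one-based.
\item $T$ has stable forking.
\item Every definable group $H$ has a definable finite-by-abelian normal subgroup $Z$ such that $H/Z$ is a stable set. Definable fields and definably simple non-abelian groups are stable sets.
\end{enumerate}
\end{cor}

By (1), the ultraproduct of an asymptotic class of finite structures \cite{MS} is either one-based or not $n$-dependent for any $n$. Part (2) verifies the stable forking conjecture \cite{KP2} for these theories; the one-based case is due to Kim \cite{Kim2}. For fields the method needs no assumption on the rank.

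\begin{theorem}\label{thm: fields}
Let $K$ be an infinite field type-definable in a simple theory $T$ which is $n$-dependent for some $n$. Then $(K,+)$ has a unique generic type, and neither $(K,+)$ nor $K^\times$ has a proper type-definable subgroup of bounded index. If $T$ is supersimple, then $K$ is algebraically closed.
\end{theorem}

In particular the conjecture of Chernikov and Hempel, along with the version for type-definable fields proposed in \cite{CH2}, holds in supersimple theories. In \cite{CH2} the supersimple case was reduced to the conjecture that supersimple fields are PAC. We do not decide their conjecture for arbitrary fields, or even for all fields with a simple theory.

The closest earlier results that we know of concern particular kinds of structures. Hempel \cite{Hem} showed that an $n$-dependent PAC field is separably closed. Chernikov and Hempel \cite[Section 7]{CH2} showed that adding a generic predicate to a geometric theory with non-disintegrated algebraic closure destroys $n$-dependence for all $n$. One-basedness is known for smoothly approximable structures \cite{ChHr}, and Baldwin, Freitag and Mutchnik \cite{BFM} proved that simple theories eliminating quantifiers in a finite relational language have finite rank and are one-based. Both classes consist of $\omega$-categorical $n$-dependent structures.

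We now describe the proof and the organization of the paper. Section \ref{sec: prelim} collects the facts that we use. Section \ref{sec: criterion} contains the main new ingredient, a criterion for stationarity (Theorem \ref{thm: criterion}). If a type $p$ is not stationary, then by $n$-dependence there is a largest $k$ such that a realization of $p$ can detect a random $k$-hypergraph on an indiscernible array. Call an element blind if it detects nothing on this array. At the top level $k$, independent blind elements are jointly blind, as long as we control their Lascar strong types (Lemma \ref{lem: absorb}). A curve with one blind generic point has infinitely many, so it is itself blind. But in a non-linear geometry we can pass a curve through a blind point and through a second point having exactly one blind coordinate, and this is a contradiction. Moving a parameter into the array is in the spirit of the reductions to singletons in \cite{CPT,CH2}, and conjugating a generic point along a curve is also a step in Buechler's theorem.

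In Section \ref{sec: rank one} we prove Theorem \ref{thm: main}. In Section \ref{sec: finite rank} we combine it with a theorem of Chatzidakis on canonical bases to obtain Theorem \ref{thm: cb} and Corollary \ref{cor: main}(1),(2). Groups and fields are treated in Section \ref{sec: groups}.

\section{Preliminaries on $n$-dependence and simplicity}\label{sec: prelim}

\subsection{Notation and forking}
Throughout, $T$ is a complete simple theory with monster model $\M$, and we work in $\M^{\eq}$. We write $\ind$ for forking independence, and $a\eqL_B b$ if $a$ and $b$ have the same Lascar strong type over $B$. The canonical base of $\Lstp(a/B)$ is denoted by $\Cb(a/B)$. A supersimple theory has \emph{finite rank} if all finite tuples have finite SU-rank. A type is \emph{stationary} if it has a unique non-forking extension to every larger set. We use the forking calculus freely, and refer to \cite{Wag} for it and for generic types of groups.

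\begin{fact}[\cite{KP,Kim1,HKP,BPW}]\label{fac: simple}\leavevmode
\begin{enumerate}
\item (Independence theorem) Let $(b_j)_{j\in J}$ be independent over $B$. Suppose that $u_j\ind_B b_j$ for all $j$, and that all $u_j$ have the same Lascar strong type over $B$. Then there is $u\ind_B (b_j)_{j\in J}$ with $u\equiv_{Bb_j}u_j$ for all $j$. Over a model, Lascar strong types are just types.
\item For all $a,B,C$ there is $a'\eqL_B a$ with $a'\ind_B C$.
\item We have $a\eqL_B b$ if and only if this holds over every finite subset of $B$, and the relation $x\eqL_z y$ is type-definable. For a complete type $q$, the condition ``$z\models q$ and $x\ind z$'' is type-definable.
\item $\Cb(a/B)$ is a hyperimaginary in $\bdd(B)$, definable over any Morley sequence in $\Lstp(a/B)$, and $a\ind_{\Cb(a/B)}B$. For $A\subseteq B$, we have $a\ind_A B$ if and only if $\Cb(a/B)\in\bdd(A)$, and then $\Cb(a/B)=\Cb(a/A)$. If $T$ is supersimple and $a$ is finite, $\Cb(a/B)$ is a set of imaginaries, algebraic over a finite subset.
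\end{enumerate}
\end{fact}

\subsection{Generalized indiscernibles}
A formula $\varphi(x;y_1,\ldots,y_n)$ is \emph{$n$-dependent} if there are no infinite sets $A_1,\ldots,A_n$ such that every subset of $A_1\times\cdots\times A_n$ is cut out by an instance $\varphi(b;y_1,\ldots,y_n)$. A theory is $n$-dependent if all such formulas are. This property is preserved by adding imaginaries and naming parameters, and it implies $k$-dependence for all $k\geq n$.

For $k\geq 1$, let $G_k$ be the generic ordered $k$-partite hypergraph. Its universe consists of countable dense linear orders without endpoints $P_1<\cdots<P_k$, each named by a predicate, and it has an edge relation $R_k\subseteq P_1\times\cdots\times P_k$. It is characterized up to isomorphism by the following extension property: for each $l\leq k$ and all finite disjoint $X,Y\subseteq\prod_{i\neq l}P_i$, every non-empty open interval of $P_l$ contains a vertex which forms an edge with all tuples in $X$ and with no tuple in $Y$. Let $O_k$ be the reduct of $G_k$ obtained by forgetting $R_k$. We refer to quantifier-free types in $O_k$ as \emph{order types}.

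Let $J$ be $G_k$ or $O_k$, and let $\ba=(a_g)_{g\in J}$ be a family of finite tuples, where the sort of $a_g$ depends only on the part containing $g$. It is \emph{$J$-indiscernible over $C$} if $\tp(a_{\bar g}/C)$ depends only on the quantifier-free type of $\bar g$ in $J$. A family $\ba'$ is \emph{$J$-based on $\ba$ over $C$} if every formula over $C$ satisfied by some $a'_{\bar g}$ is also satisfied by $a_{\bar h}$ for some $\bar h$ with the same quantifier-free type in $J$ as $\bar g$.

\begin{fact}[{\cite[Corollary 4.8 and Proposition 6.3]{CPT}, see also \cite[Section 2]{CH2}}]\label{fac: CPT}\leavevmode
\begin{enumerate}
\item For $J\in\{G_k,O_k\}$, any family $\ba$ and any small set $C$, there is a family which is $J$-indiscernible over $C$ and $J$-based on $\ba$ over $C$.
\item Suppose that $T$ is $k$-dependent. If $\ba$ is $O_k$-indiscernible over $\emptyset$ and $G_k$-indiscernible over $b$, then it is $O_k$-indiscernible over $b$.
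\end{enumerate}
\end{fact}

\subsection{Stable types and one-based types}
A partial type $\pi(x)$ is \emph{stable} if there are no formula $\varphi(x,y)$, realizations $(a_i)_{i<\omega}$ of $\pi$ and tuples $(b_j)_{j<\omega}$ with $\models\varphi(a_i,b_j)\iff i\leq j$. A definable set is stable if its defining formula is, equivalently if all complete types in it are. A type $q\in S(A)$ is \emph{one-based} if $\Cb(u/C)\in\bdd(Au)$ for every finite tuple $u$ of realizations of $q$ and every $C\supseteq A$. Both properties pass to extensions.

\begin{fact}\label{fac: stable}\leavevmode
\begin{enumerate}
\item (See e.g.\ \cite{ACP}) A type over $A$ is stable if and only if, for some $\lambda\geq|A|+|T|$, it has at most $\lambda$ completions over any set of size $\lambda$. If $\tp(a/A)$ and $\tp(b/Aa)$ are stable, then so is $\tp(c/A)$ for every $c\in\acl(Aab)$.
\item A stable definable set $X$ is stably embedded, and canonical bases of types in $X$ lie in $X^{\eq}$. So forking, Morley rank and one-basedness for types in $X$ can be computed in the induced structure.
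\item \cite{Wag2} A type analysable in one-based types is one-based. In particular, a type with a one-based non-forking extension is one-based.
\end{enumerate}
\end{fact}

The analogue of the last statement for stability is well known, and we recall its proof.

\begin{lemma}\label{lem: descent}
If $a\ind_A B$ and $\tp(a/AB)$ is stable, then $\tp(a/A)$ is stable.
\end{lemma}
\begin{proof}
Otherwise the instability of $\tp(a/A)$ is shown by an $A$-indiscernible sequence $(a_i,b_i)_{i<\omega}$ with $a_0=a$. As $\tp(B/Aa)$ does not divide over $A$, there is $B'$ with $a_iB'\equiv_A aB$ for all $i$. So a conjugate of $\tp(a/AB)$ is unstable.
\end{proof}

\section{A criterion for stationarity}\label{sec: criterion}

In this section we fix a small model $M$ and a type $p\in S(M)$ in finitely many variables. \emph{We name $M$ by constants}, so that types, independence, indiscernibility and algebraic closure are all over $M$. Our goal is the following theorem. One should think of $C$ as the parameter of a curve, and of $u$ and $(x,y)$ as two points on it.

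\begin{theorem}\label{thm: criterion}
Let $T$ be simple and $n$-dependent. Suppose that there are finite tuples $x,u$, a realization $y$ of $p$ and a small set $C$ such that:
\begin{enumerate}[\upshape(a)]
\item $u$ is a tuple of realizations of $p$, which we call its entries;
\item $y\ind xu$;
\item for every Morley sequence $I$ in $\Lstp(u/C)$ with $I\ind_C xy$, there are entries $f_1,\ldots,f_t$ of terms of $I$ such that $\{x,f_1,\ldots,f_t\}$ is independent and $y\in\acl(xf_1\ldots f_t)$.
\end{enumerate}
Then $p$ is stationary.
\end{theorem}

\subsection{Arrays and witnesses}

\begin{defn}
A \emph{$k$-array} is an $O_k$-indiscernible family $\ba=(a_g)_{g\in G_k}$ of finite tuples. We also write $\ba$ for the set of its terms. A \emph{$k$-witness} is a pair $(\ba,w)$ such that $\ba$ is a $k$-array, $w\models p$, $w\ind\ba$, and $\ba$ is $G_k$-indiscernible but not $O_k$-indiscernible over $w$.
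\end{defn}

By Fact \ref{fac: CPT}(2), if $T$ is $n$-dependent then there are no $k$-witnesses for $k\geq n$.

\begin{lemma}\label{lem: extract}
Let $\ba$ be a $k$-array and $d$ a finite tuple.
\begin{enumerate}
\item There is $d'\equiv d$ such that $d'\ind\ba$ and $\ba$ is $O_k$-indiscernible over $d'$.
\item Suppose that $d\ind\ba$, and let $\ba'$ be $G_k$-based on $\ba$ over $d$. Then $\ba'$ is a $k$-array and $d\ind\ba'$. If $\ba$ is $G_k$-indiscernible over a subtuple $d_0$ of $d$, then $\ba'\equiv_{d_0}\ba$. If $d_1,d_2$ are subtuples of $d$ with $d_1\eqL_{\ba}d_2$, then $d_1\eqL_{\ba'}d_2$.
\item If $\ba$ is $O_k$-indiscernible over $d$, then it is $O_k$-indiscernible over $\acl(d)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(2) Each $\tp(a'_{\bar g}/d)$ is a limit of types $\tp(a_{\bar h}/d)$, where $\bar h$ has the same quantifier-free type in $G_k$ as $\bar g$. These $a_{\bar h}$ all have the type of $a_{\bar g}$, and they do so over $d_0$ if $\ba$ is $G_k$-indiscernible over $d_0$. This gives $\ba'\equiv\ba$ and $\ba'\equiv_{d_0}\ba$. The other two assertions pass to the limit by Fact \ref{fac: simple}(3).

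(1) We may assume that $d\ind\ba$. Let $\ba'$ be $O_k$-indiscernible over $d$ and $O_k$-based on $\ba$ over $d$. As in (2), $\ba'\equiv\ba$ and $d\ind\ba'$. Now apply an automorphism taking $\ba'$ to $\ba$.

(3) Let $\bar g,\bar h$ have the same order type. Choose $\bar\imath$ of this order type lying above both of them in every part. Each of the pairs $(a_{\bar g},a_{\bar\imath})$ and $(a_{\bar h},a_{\bar\imath})$ begins a $d$-indiscernible sequence. Hence $a_{\bar g}\eqL_d a_{\bar h}$.
\end{proof}

\begin{lemma}\label{lem: level one}
If $p$ is not stationary, then there is a $1$-witness.
\end{lemma}
\begin{proof}
There is a formula $\varphi(z,b)$ such that neither $p(z)\cup\{\varphi(z,b)\}$ nor $p(z)\cup\{\neg\varphi(z,b)\}$ forks. Let $(b_g)_{g\in G_1}$ be a Morley sequence in $\tp(b)$. By the independence theorem there is $w\models p$, independent from this sequence, with $\models\varphi(w,b_g)\iff R_1(g)$. Let $\ba$ be $G_1$-indiscernible over $w$ and $G_1$-based on $(b_g)$ over $w$. Then $\models\varphi(w,a_g)\iff R_1(g)$, so $(\ba,w)$ is a $1$-witness by Lemma \ref{lem: extract}(2).
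\end{proof}

\subsection{Absorbing an independent element}
The next lemma shows that a pattern which is only detected by two independent parameters jointly gives rise to a witness of the next dimension. The subtuple $u_0$ is there to keep control of Lascar strong types when the array is permuted.

\begin{lemma}\label{lem: absorb}
Suppose that there is no $(k+1)$-witness. Let $\ba$ be a $k$-array, $v$ a finite tuple and $u\models p$. Assume that:
\begin{enumerate}[\upshape(i)]
\item $v\ind\ba$ and $u\ind v\ba$;
\item $\ba$ is $O_k$-indiscernible over $v$ and $G_k$-indiscernible over $uv$;
\item $u\eqL_{\ba}u_0$ for some subtuple $u_0$ of $v$.
\end{enumerate}
Then $\ba$ is $O_k$-indiscernible over $uv$.
\end{lemma}

\begin{proof}
Suppose not. Fix tuples $\bar g,\bar h$ in $G_k$ of the same order type and a formula $\varphi$ with
$$\models\varphi(u,v,a_{\bar g})\wedge\neg\varphi(u,v,a_{\bar h}).$$
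We construct a $(k+1)$-witness. Identify $O_k$ with the union of the first $k$ parts of $O_{k+1}$.

\begin{claim}
There is a sequence $(v_j)_{j\in P_{k+1}}$ of realizations of $\tp(v/\ba)$, independent over $\ba$, such that $\bb:=(\ba,(v_j)_j)$ is a $(k+1)$-array.
\end{claim}
\begin{proof}
Start with a Morley sequence $(v_j)_{j\in P_{k+1}}$ in $\tp(v/\ba)$. Since $v\ind\ba$, we have $v_j\ind\ba v_{<j}$ for all $j$. Let $(\ba',(v'_j)_j)$ be $O_{k+1}$-indiscernible and $O_{k+1}$-based on $(\ba,(v_j)_j)$. By (ii), the type of $v_ja_{\bar\imath}$ depends only on the order type of $\bar\imath$. Hence $\ba'v'_j\equiv\ba v$ for all $j$. By Fact \ref{fac: simple}(3) we still have $v'_j\ind\ba'v'_{<j}$. Now apply an automorphism taking $\ba'$ to $\ba$.
\end{proof}

For $j\in P_{k+1}$, let $G^j$ be the expansion of $O_k$ by the edge relation $R_{k+1}(-,\ldots,-,j)$. It inherits the extension property from $G_{k+1}$, so there is an isomorphism $\tau_j\colon G_k\to G^j$. In particular, $\tau_j$ is an automorphism of $O_k$.

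\begin{claim}\label{cla: amalg}
There is $w\models p$ with $w\ind\bb$ such that, for all $j\in P_{k+1}$ and all $\bar\imath$ in $O_k$:
\begin{itemize}
\item $\models\varphi(w,v_j,a_{\bar\imath})$ if $\bar\imath$ and $\tau_j(\bar g)$ have the same quantifier-free type in $G^j$;
\item $\models\neg\varphi(w,v_j,a_{\bar\imath})$ if $\bar\imath$ and $\tau_j(\bar h)$ have the same quantifier-free type in $G^j$.
\end{itemize}
\end{claim}
\begin{proof}
As $\ba$ is $O_k$-indiscernible over $v$ and $v_j\equiv_{\ba}v$, there is an automorphism $\sigma_j$ with $\sigma_j(v)=v_j$ and $\sigma_j(a_g)=a_{\tau_j(g)}$ for all $g$. It maps the set $\ba$ onto itself. Let $u_j:=\sigma_j(u)$. Then $u_j\models p$ and $u_j\ind v_j\ba$. Since $\ba$ is $G_k$-indiscernible over $uv$, both requirements hold for this $j$ with $u_j$ in place of $w$.

By (iii) we have $u_j\eqL_{\ba}\sigma_j(u_0)$, and $\sigma_j(u_0)$ is the subtuple of $v_j$ in the position of $u_0$. The sequence $(v_j)_j$ is indiscernible over $\ba$, so these subtuples all have the same Lascar strong type over $\ba$. Hence so do the $u_j$. By the independence theorem over $\ba$, there is $w\ind_{\ba}(v_j)_j$ with $w\equiv_{\ba v_j}u_j$ for all $j$. Then $w\ind\ba$, and so $w\ind\bb$.
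\end{proof}

Let $\bb'$ be $G_{k+1}$-indiscernible over $w$ and $G_{k+1}$-based on $\bb$ over $w$. By Lemma \ref{lem: extract}(2), it is a $(k+1)$-array independent from $w$. The quantifier-free type of $(\bar\imath,j)$ in $G_{k+1}$ determines that of $\bar\imath$ in $G^j$, so the conclusion of Claim \ref{cla: amalg} remains true for $\bb'$. The tuples $(\tau_j(\bar g),j)$ and $(\tau_j(\bar h),j)$ have the same order type, so $\bb'$ is not $O_{k+1}$-indiscernible over $w$. Thus $(\bb',w)$ is a $(k+1)$-witness, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm: criterion}}
Suppose that $p$ is not stationary. By Lemma \ref{lem: level one} and $n$-dependence, there is a largest $k$ for which a $k$-witness exists. Applying an automorphism, we may take a $k$-witness of the form $(\ba,y)$. Conditions (a)--(c) are invariant under automorphisms, so we are free to move $x,u,C$ over $y$.

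\smallskip
\emph{Step 1: placing $x,u$ and $C$.} By Lemma \ref{lem: extract}(1) there is $x_1u_1\equiv xu$ such that $x_1u_1\ind\ba$ and $\ba$ is $O_k$-indiscernible over $x_1u_1$. We also have $y\ind\ba$, and $xu\ind y$ by (b). By the independence theorem over $M$, some tuple independent from $y\ba$ realizes both $\tp(xu/y)$ and $\tp(x_1u_1/\ba)$. We may assume that this tuple is $xu$, so that $xuy\ind\ba$. Moving $C$ over $xuy$, we may also assume that $C\ind_{xuy}\ba$. Thus
\begin{equation}\label{eq: step1}
Cxuy\ind\ba,\quad\text{and $\ba$ is $O_k$-indiscernible over $xu$.}
\end{equation}

\emph{Step 2: conjugating $u$.} Let $I=(u^i)_{i<\omega}$ be a Morley sequence in $\Lstp(u/C\ba)$ with $I\ind_{C\ba}xy$. As $u\ind_C\ba$, we have $u^i\ind_C\ba u^{<i}$ for all $i$. So $I$ is a Morley sequence in $\Lstp(u/C)$ and $I\ind_C\ba$. By transitivity, $I\ind_C\ba xy$. Let $\bar f=(f_1,\ldots,f_t)$ be given by (c). From $I\ind_{Cxy}\ba$ and \eqref{eq: step1} we get $xy\bar f\ind\ba$. Each $f_i$ has the same Lascar strong type over $\ba$ as some entry of $u$.

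\smallskip
\emph{Step 3: an independent copy of $u$.} Choose $u'\eqL_{x\ba}u$ with $u'\ind_{x\ba}y\bar f$, and put $d:=xu'y\bar f$. By \eqref{eq: step1} we have $u'\ind_x\ba$, hence $u'\ind_x\ba y\bar f$. Together with $xy\bar f\ind\ba$, this gives $d\ind\ba$. Together with the independence of $\{x,f_1,\ldots,f_t\}$, it gives
\begin{equation}\label{eq: step3}
f_i\ind xu'f_{<i}\quad\text{for all }i\leq t.
\end{equation}
So the array $\ba$ has the following properties:
\begin{enumerate}
\item $d\ind\ba$;
\item $\ba$ is $O_k$-indiscernible over $xu'$;
\item $\ba$ is $G_k$-indiscernible but not $O_k$-indiscernible over $y$;
\item each $f_i$ has the same Lascar strong type over $\ba$ as some entry of $u'$.
\end{enumerate}
By Lemma \ref{lem: extract}(2), all four are preserved when we replace $\ba$ by an array $G_k$-based on it over $d$. So we may assume in addition that $\ba$ is $G_k$-indiscernible over $d$.

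\smallskip
\emph{Step 4: absorbing $\bar f$.} We show by induction on $i\leq t$ that $\ba$ is $O_k$-indiscernible over $xu'f_1\ldots f_i$. For $i=0$ this is (2). For the inductive step, apply Lemma \ref{lem: absorb} with $v:=xu'f_{<i}$ and with $f_i$ in the role of $u$. There is no $(k+1)$-witness by the choice of $k$, and $f_i\models p$ by (a). Assumption (i) follows from (1) and \eqref{eq: step3}. Assumption (ii) follows from the inductive hypothesis and $G_k$-indiscernibility over $d$. Assumption (iii) is (4).

Hence $\ba$ is $O_k$-indiscernible over $x\bar f$. Since $y\in\acl(x\bar f)$, Lemma \ref{lem: extract}(3) shows that it is $O_k$-indiscernible over $y$. This contradicts (3). \qed

\section{Types of rank one}\label{sec: rank one}

In this section we prove Theorem \ref{thm: main}. Recall that the realizations of a type of SU-rank $1$ form a pregeometry under algebraic closure, over any base containing its domain. The SU-rank of a tuple of realizations is its dimension.

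\subsection{Non-linear types are stable}

\begin{prop}\label{prop: stable}
Let $T$ be simple and $n$-dependent, and let $q\in S(A)$ have SU-rank $1$. If $q$ is not one-based, then $q$ is stable, and its non-forking extensions to models are stationary.
\end{prop}
\begin{proof}
Let $p$ be a non-forking extension of $q$ to a model $M$. By Fact \ref{fac: stable}(3), $p$ is not one-based. So there are a finite tuple $u$ of realizations of $p$ and a set $C\supseteq M$ such that $e:=\Cb(u/C)\notin\bdd(Mu)$. We verify the assumptions of Theorem \ref{thm: criterion}.

Choose $u^*\eqL_C u$ with $u^*\ind_C u$. Then $\Cb(u^*/Cu)=e\notin\bdd(Mu)$, so $\tp(u^*/Cu)$ forks over $Mu$. Let $x$ be a basis of $u^*$ over $C$. Then
$$\dim(u^*/Mu)>\dim(u^*/Cu)=|x|,$$
so some entry $y$ of $u^*$ is not in $\acl(Mxu)$. This gives (b).

Let $I$ be a Morley sequence in $\Lstp(u/C)$. We have $y\in\acl(Cx)$, and $y\ind_{Mex}C$ since $u^*\ind_{e}C$. Hence $y\in\bdd(Mex)$. As $e$ is definable over $I$, it follows that $y\in\acl(MxI)$. A minimal set of entries $f_1,\ldots,f_t$ of terms of $I$ with $y\in\acl(Mxf_1\ldots f_t)$ is algebraically independent over $Mx$. This gives (c).

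Thus $p$ is stationary. Over any $B\supseteq M$ it has exactly one non-algebraic extension, and so at most $|B|+|T|$ extensions in all. So $p$ is stable, and $q$ is stable by Lemma \ref{lem: descent}.
\end{proof}

\subsection{Strongly minimal sets}
To finish the proof we place the type inside a stable definable set and apply Buechler's theorem there.

\begin{fact}[\cite{Bue}]\label{fac: Buechler}
In a stable theory, a stationary type of a weakly minimal set is one-based or has Morley rank $1$.
\end{fact}

We use the Shelah degree $D$, see \cite[Section 5.1]{Wag}. For formulas, $D(\varphi)\geq\alpha+1$ if $\varphi$ is implied by a formula of degree at least $\alpha$ which divides over the parameters of $\varphi$. The degree of a type is the least degree of a formula in it. In a supersimple theory $D$ takes ordinal values and has the following standard properties:
\begin{itemize}
\item a type has an extension of the same degree to every larger set;
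\item a forking extension has strictly smaller degree;
\item if $b\in\acl(Aa)$, then $D(b/A)\leq D(a/A)$.
\end{itemize}
The next argument adapts the classical proof that a non-trivial minimal type in a superstable theory is weakly minimal, see \cite{Pil1}.

\begin{prop}\label{prop: sm}
Let $T$ be supersimple and $n$-dependent, and let $q$ be a type of SU-rank $1$ which is not one-based. Then some non-forking extension of $q$ contains a strongly minimal formula.
\end{prop}
\begin{proof}
Let $p$ be a non-forking extension of $q$ to a model $M$. It is not one-based, and by Proposition \ref{prop: stable} it is stable and stationary. We write $p|B$ for its non-forking extension to $B$. A stable minimal type with trivial pregeometry is one-based, so there is a minimal dependent set of at least three realizations of $p$. Enlarging $M$ to contain all but three of them, we may assume that there are $a,b,c\models p$ which are pairwise independent but not independent over $M$. Choose $\chi(x,y,z)\in\tp(abc/M)$ such that for any values of two of the variables there are only finitely many solutions in the third.

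Let $\alpha:=D(p)$, and let $\varphi\in p$ have degree $\alpha$. An extension of $p$ of degree $\alpha$ does not fork over $M$, so $D(p|B)=\alpha$ for all $B\supseteq M$. The global non-forking extension of $p$ is definable over $M$: by stationarity and Fact \ref{fac: simple}(3), the set of parameters $d$ for which it contains $\theta(x,d)$ is type-definable, and so is its complement. Hence the set
$$X:=\big\{b' : \ \models\varphi(b')\ \text{ and }\ \exists z\,(\varphi(z)\wedge\chi(x,b',z))\in p|Mb'\big\}$$
is definable over $M$. It contains $b$.

\begin{claim}
If $B\supseteq M$ and $b'\in X\setminus\acl(B)$, then $b'\ind_M B$ and $\tp(b'/M)$ is stable.
\end{claim}
\begin{proof}
Take $a'\models p|Bb'$ and $c'$ with $\models\varphi(c')\wedge\chi(a',b',c')$. The type $\tp(a'b'/Bb')$ forks over $B$ and has degree at least $\alpha$. So $D(a'b'/B)>\alpha\geq D(c'/B)$, and therefore $a'b'\notin\acl(Bc')$. As $a'$ and $b'$ are interalgebraic over $Bc'$, we get $a'\notin\acl(Bc')$, that is, $a'\models p|Bc'$. Hence $\tp(b'/Bc')$ is stable and has degree $\alpha$. Since $D(b'/M)\leq\alpha$, it does not fork over $M$. Now apply Lemma \ref{lem: descent}.
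\end{proof}

By the claim, $X$ is a stable set and its induced structure over $M$ is weakly minimal. By Facts \ref{fac: stable}(2) and \ref{fac: Buechler}, $p$ has Morley rank $1$. As $p$ is a type over a model, it contains a strongly minimal formula.
\end{proof}

Propositions \ref{prop: stable} and \ref{prop: sm} together give Theorem \ref{thm: main}.

\begin{remark}
No bound on $n$ holds on the linear side of the dichotomy. For $n\geq 2$, the random $n$-uniform hypergraph is one-based of SU-rank $1$, and it is $n$-dependent but not $(n-1)$-dependent \cite{CPT}.
\end{remark}

\section{Theories of finite rank}\label{sec: finite rank}

\emph{Throughout this section, $T$ is supersimple of finite rank and $n$-dependent.} We identify $\Cb(a/B)$ with a finite tuple interalgebraic with it.

\subsection{Canonical bases}
Let $\Sigma$ be the family of all types of SU-rank $1$ that are not one-based. Recall that $\tp(c/E)$ is \emph{almost $\Sigma$-internal} if there are a set $F\supseteq E$ with $c\ind_E F$, and a tuple $\bar d$ of realizations of types in $\Sigma$ based on $F$, such that $c\in\acl(F\bar d)$. It is \emph{$\Sigma$-analysable} if $c\in\acl(Ec_1\ldots c_m)$, where each $\tp(c_i/Ec_{<i})$ is almost $\Sigma$-internal. The following holds in every supersimple theory of finite rank.

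\begin{fact}[Chatzidakis \cite{Cha}, see also \cite{PW}]\label{fac: weak CBP}
For every finite tuple $a$ and every set $B$, the type of $\Cb(a/B)$ over $\acl(a)\cap\acl(B)$ is $\Sigma$-analysable. In particular, if $\Sigma$ is empty then $T$ is one-based.
\end{fact}

\begin{proof}[Proof of Theorem \ref{thm: cb}]
All types in $\Sigma$ are stable by Theorem \ref{thm: main}. If $\tp(c/E)$ is almost $\Sigma$-internal, with $F$ and $\bar d$ as above, then $\tp(c/F)$ is stable by Fact \ref{fac: stable}(1), and so $\tp(c/E)$ is stable by Lemma \ref{lem: descent}. By Fact \ref{fac: stable}(1) again, $\Sigma$-analysable types are stable. We conclude by Fact \ref{fac: weak CBP}.
\end{proof}

\subsection{Pseudofinite and $\omega$-categorical theories}

\begin{fact}\label{fac: loc mod}
A strongly minimal structure is locally modular, hence one-based, if it is $\omega$-categorical \cite{Zil,CHL} or pseudofinite \cite{Hru,Pil2}.
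\end{fact}

\begin{proof}[Proof of Corollary \ref{cor: main}(1)]
Suppose that $T$ is not one-based. Then $\Sigma$ is non-empty. By Theorem \ref{thm: main} and Fact \ref{fac: stable}(3), there is a strongly minimal set $X$, definable over a finite tuple $d$, whose generic type is not one-based. Being pseudofinite and being $\omega$-categorical are both inherited by the structure induced on $X$ over $d$. This contradicts Facts \ref{fac: loc mod} and \ref{fac: stable}(2).
\end{proof}

\subsection{Stable forking}
Recall that $T$ has \emph{stable forking} if, whenever $\tp(a/B)$ forks over $A\subseteq B$, it contains a formula $\varphi(x,b)$ which forks over $A$, where $\varphi(x,y)$ is a stable formula without parameters.

\begin{lemma}\label{lem: cofinal}
For every finite tuple $a$ and every set $B$ there is a finite tuple $c\in\acl(B)$ such that $\SU(a/c)=\SU(a/B)$ and $\tp(a/c)$ is implied by the instances of stable formulas that it contains.
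\end{lemma}
\begin{proof}
As the rank is finite, there is a finite tuple $e$ with $\acl(e)=\acl(a)\cap\acl(B)$. Let $c$ consist of $\Cb(a/B)$ and $e$. Then $\SU(a/c)=\SU(a/B)$, and $\tp(c/e)$ is stable by Theorem \ref{thm: cb} and Lemma \ref{lem: descent}. Write $y^0$ for the part of the variable $y$ that corresponds to $e$.

Let $\theta(x,y)\in\tp(ac)$. Strengthening it, we may assume that for each $x$ at most $m$ values of $y^0$ occur among its solutions. Call $(a_i,c_i)_{i<N}$ a $\theta$-ladder if $\models\theta(a_i,c_j)\iff i\leq j$. By stability of $\tp(c/e)$ and compactness, there are $\rho(y)\in\tp(c)$ and $N$ such that there is no $\theta$-ladder of length $N$ in which all $c_j$ satisfy $\rho$ and have the same $y^0$-part.

Let $\psi:=\theta\wedge\rho$. In a $\psi$-ladder of length $mN$ we have $\models\psi(a_0,c_j)$ for all $j$. So all $c_j$ satisfy $\rho$, and $N$ of them have the same $y^0$-part, which is impossible. Thus $\psi(x,y)$ is a stable formula in $\tp(ac)$ implying $\theta$.
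\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: main}(2)]
Suppose that $\tp(a/B)$ forks over $A\subseteq B$. Let $\pi$ be the set of instances of stable formulas in $\tp(a/\acl(B))$. We claim that $\pi$ forks over $A$. If not, take $a'\models\pi$ with $a'\ind_A B$. Stable formulas are closed under Boolean combinations, so $a$ and $a'$ satisfy the same instances of stable formulas over $\acl(B)$. Let $c$ and $c'$ be given by Lemma \ref{lem: cofinal} for $(a,B)$ and $(a',A)$ respectively. Then $a\equiv_c a'$ and $a\equiv_{c'}a'$, so
\begin{align*}
\SU(a/A)&\leq\SU(a/c')=\SU(a'/c')=\SU(a'/A)\\
&=\SU(a'/B)\leq\SU(a'/c)=\SU(a/c)=\SU(a/B).
\end{align*}
This contradicts forking and proves the claim.

Hence some $\psi(x,d)\in\pi$, with $\psi$ stable, forks over $A$. Let $\chi(y,b)$ isolate $\tp(d/B)$, where every instance of $\chi(y,z)$ has at most $m$ solutions. The formula $\varphi(x,z):=\exists y\,(\chi(y,z)\wedge\psi(x,y))$ is stable, as each of its instances is a union of at most $m$ instances of $\psi$. Finally, $\varphi(x,b)\in\tp(a/B)$ is a finite disjunction of $B$-conjugates of $\psi(x,d)$, so it forks over $A$.
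\end{proof}

\section{$n$-dependent groups and fields in simple theories}\label{sec: groups}

\subsection{Groups of finite rank}
For a group $H$, let $Z$ be the normal subgroup consisting of the elements whose centralizer has finite index. If $H$ is definable in a simple theory, then these indices are uniformly bounded and $Z$ is definable \cite[Chapter 4]{Wag}. Hence $Z$ has finite derived subgroup by Neumann's theorem \cite{Neu}. We follow the argument used by Kowalski and Pillay \cite{KoP} for groups with the canonical base property.

\begin{proof}[Proof of Corollary \ref{cor: main}(3)]
Let $H$ be definable over a model $M$. Let $x,g,h$ be independent generic elements of $H$ over $M$. Put $u:=(x,x^gh)$ and $c:=\Cb(u/Mgh)$. As $x^gh$ is generic over $Mxg$, we have $g\ind_M u$.

\begin{claim}
The coset $gZ$ is algebraic over $Mc$.
\end{claim}
\begin{proof}
Choose $g'h'\eqL_{Mc}gh$ with $g'h'\ind_{Mc}gh$. Since $u\ind_{Mc}gh$, the independence theorem gives $u_1=(x_1,y_1)$, independent from $ghg'h'$ over $Mc$, such that both $u_1gh$ and $u_1g'h'$ have the type of $ugh$ over $Mc$. So $y_1=x_1^gh=x_1^{g'}h'$. Also $x_1\ind_M c$, so $x_1$ is generic over $Mghg'h'$.

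Let $(x_2,y_2)$ be an independent conjugate of $u_1$ over $Mghg'h'$, and let $z:=x_1x_2^{-1}$. Then $z^g=y_1y_2^{-1}=z^{g'}$. So the centralizer of $g'g^{-1}$ contains the element $z$, which is generic over $Mgg'$. It therefore has finite index, and $gZ=g'Z$. Thus $gZ$ is independent from itself over $Mc$.
\end{proof}

By Theorem \ref{thm: cb} and Lemma \ref{lem: descent}, $\tp(c/Mu)$ is stable. Hence so is $\tp(gZ/Mu)$, and by Lemma \ref{lem: descent} so is $\tp(gZ/M)$. Every element of $H$ is a product of two generic elements, so $H/Z$ is stable by Fact \ref{fac: stable}(1).

If $H$ is infinite, non-abelian and definably simple, then $Z$ is trivial. The same is true of the affine group $K\rtimes K^\times$ of an infinite definable field $K$. So these groups, and with them $K$, are stable.
\end{proof}

\subsection{Proof of Theorem \ref{thm: fields}}
Now $T$ is only assumed to be simple and $n$-dependent. Let $K$ be type-definable over a model $M$. Generic means generic for $(K,+)$, and genericity and independence are over $M$ unless stated otherwise.

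\begin{claim}\label{cla: lines}
Let $x_0\neq x_1$, and let $y_i=\alpha x_i+\beta$ for $i=0,1$. Then $x_0,x_1,\alpha,\beta$ are independent generics if and only if $x_0,x_1,y_0,y_1$ are.
\end{claim}
\begin{proof}
A map $t\mapsto\lambda t+\mu$ with $\lambda\neq0$ preserves genericity over any set over which $\lambda,\mu$ are definable. So we may replace $\beta$ by $y_0=\beta+\alpha x_0$, and then $\alpha$ by $y_1=(x_1-x_0)\alpha+y_0$. Both steps are reversible.
\end{proof}

\begin{claim}
Every generic type $p\in S(M)$ is stationary.
\end{claim}
\begin{proof}
Take independent realizations $x_0,y_0,\alpha$ of $p$, and put $\beta:=y_0-\alpha x_0$. Then $x_0,\alpha,\beta$ are independent generics. Let $C:=M\alpha\beta$ and $u:=(x_0,y_0)$, and let $(x,y)$ be a conjugate of $u$ over $C$ which is independent from $u$ over $C$. We check the assumptions of Theorem \ref{thm: criterion}. Condition (a) is clear. As $x_0,x,\alpha,\beta$ are independent generics, (b) follows from Claim \ref{cla: lines}.

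For (c), let $(x_1,y_1)$ and $(x_2,y_2)$ be the first two terms of $I$. Then $x_1,y_1,x_2,y_2$ are independent by Claim \ref{cla: lines}. Moreover $x\ind_M I$, since $x\ind_M C$ and $x\ind_C I$. Finally, $y=\alpha x+\beta$ is definable over $xx_1y_1x_2y_2$.
\end{proof}

Let $p,q\in S(M)$ be generic. Take independent $x_0,x_1,y_0\models p$ and $y_1\models q$, and define $\alpha,\beta$ by $y_i=\alpha x_i+\beta$. By Claim \ref{cla: lines}, both $x_0$ and $x_1$ are independent from $\alpha\beta$. By stationarity they have the same type over $M\alpha\beta$. Hence $y_0\equiv_M y_1$ and $p=q$. So the generic type is unique, over every model over which $K$ is defined.

Let $N\leq K^\times$ be type-definable of bounded index. Enlarging $M$, we may assume that $N$ is defined over $M$ and that $M$ meets every coset of $N$. Let $x$ be generic. For every $s\in K^\times$ lying in $M$, the element $sx$ is also generic, so it has the same type as $x$ and lies in the same coset. Thus $s\in N$, and $N=K^\times$. The same argument with $s+x$ applies to subgroups of $(K,+)$.

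Finally, assume that $T$ is supersimple. Let $L$ be a finite extension of $K$, so $L$ is type-definable as well. The endomorphisms $x\mapsto x^\ell$ of $L^\times$, for $\ell$ prime, have finite kernel. So does the endomorphism $x\mapsto x^r-x$ of $(L,+)$ if the characteristic is $r>0$. Their images are therefore type-definable subgroups of full SU-rank, hence of bounded index, and so all these maps are surjective. Thus every finite extension of $K$ is perfect and has no Kummer or Artin--Schreier extensions. By Macintyre's Galois-theoretic argument \cite{Mac}, $K$ is algebraically closed. \qed

\medskip
We end with two questions suggested by the proof.

\begin{problem}
In a supersimple $n$-dependent theory, is every regular type either locally modular or non-orthogonal to a stationary regular type?
\end{problem}

\begin{problem}
Is there an analogue of Theorem \ref{thm: criterion} for Kim-independence in NSOP$_1$ theories? This would cover the multilinear spaces over algebraically closed fields studied in \cite{CH3}.
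\end{problem}

\end{document}
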